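\documentclass[11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\height}{ht}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\Fdot}{F_{\bullet}}

\begin{document}

\title{Absolute integral closures are almost Cohen-Macaulay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{Mathematics Subject Classification: Primary 13D22; Secondary 13D45, 13B22, 14F17.}

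\begin{abstract}
Let $R^+$ be the integral closure of an excellent local domain $R$ in an algebraic closure of its fraction field. If the residue characteristic is positive, then $H^i_\m(R^+)=0$ for $i<\dim R$, by theorems of Hochster-Huneke and Bhatt. This fails in equal characteristic zero, and Roberts, Singh and Srinivas asked whether these modules are nevertheless {\it almost zero}, that is, whether each class is killed by elements of arbitrarily small valuation. We prove that they are, in every dimension and for every real valuation that is nonnegative on $R$. The proof shows that the higher cohomology of a semiample line bundle on a projective scheme is killed, on finite covers, by arbitrarily small divisors.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m)$ be a complete local domain of dimension $d$, and let
$$
\Fdot:\qquad 0\to F_d\to\cdots\to F_1\to F_0\to 0
$$
be a complex of finitely generated free modules with homology of finite length. Many questions about intersection multiplicities lead to the Euler characteristic
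$$
\chi(\Fdot)=\sum_{i=0}^d(-1)^i\ell(H_i(\Fdot)).
$$
Over a singular ring there are two difficulties with this number. The first is that it may differ from the Dutta multiplicity $\chi_\infty(\Fdot)$. The difference is governed by the Todd class of $R$, and it vanishes over {\it Roberts rings}. Kurano and Singh \cite{KS} showed that, even among the cones over Grassmannians, Roberts rings are exceptional. The second difficulty is that $\Fdot$ has higher homology when $R$ is not Cohen-Macaulay.

The first difficulty disappears over a sufficiently large finite extension of $R$, as we recall in \S\ref{background}. One would like the second to disappear as well. This is a question about the {\it absolute integral closure}\/ $R^+$, the integral closure of $R$ in an algebraic closure $\overline K$ of its fraction field $K$. The following theorem is due to Hochster and Huneke \cite{HH2} in characteristic $p$, and to Bhatt \cite{Bh3} in mixed characteristic.

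\begin{theorem}[Hochster-Huneke, Bhatt]\label{HHB}
Let $(R,\m)$ be an excellent local domain whose residue field has positive characteristic. Then $H^i_\m(R^+)=0$ for $i<\dim R$.
\end{theorem}

For rings containing $\QQ$ the conclusion is false in every dimension $d\ge3$. Indeed, the trace map splits every finite extension of a normal domain, so no local cohomology class of such a domain dies in $R^+$.

There is a weaker statement that the trace does not rule out. Fix a real valuation $v$ of $\overline K$ which is nonnegative on $R$. An $R^+$-module $M$ is {\it almost zero}\/ if, for every $\eta\in M$ and every $\varepsilon>0$, there is an element $c\in R^+$ with $v(c)<\varepsilon$ and $c\eta=0$. Elements of small valuation were used by Hochster and Huneke \cite{HH1} to define dagger closure, and by Heitmann \cite{He} to prove the direct summand conjecture in dimension three. Roberts, Singh and Srinivas \cite{RSS} asked whether the image of $H^i_\m(R)$ in $H^i_\m(R^+)$ is always almost zero for $i<d$; see also \cite{Ro2}. Our main result answers this question.

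\begin{theorem}\label{main}
Let $(R,\m)$ be an excellent local domain, and let $v$ be any real valuation of $\overline K$ which is nonnegative on $R$.
\begin{enumerate}
\item For every ideal $I\subseteq\m$ and every $i<\height I$, the module $H^i_I(R^+)$ is almost zero.
\item For every system of parameters $x_1,\dots,x_d$ of $R$ and every $1\le j\le d$, the module
$$
\frac{(x_1,\dots,x_{j-1})R^+:_{R^+}x_j}{(x_1,\dots,x_{j-1})R^+}
$$
is almost zero.
\end{enumerate}
\end{theorem}

If $v$ is positive on $\m$, then $R^+/\m R^+$ is not almost zero, since $\m$ is finitely generated. Thus $R^+$ is an {\it almost Cohen-Macaulay algebra}\/ in the sense of Roberts. For rings containing $\QQ$, the proof does not use Theorem~\ref{HHB}. In mixed characteristic it uses that theorem at the primes containing $p$, and the new information is at the other primes.

The earlier results in characteristic zero known to us concern graded rings and special classes. In \cite{RSS}, multiplication maps on the Albanese variety are used to treat classes in $H^2_\m(R)$, that is, in the first cohomology of $\Proj R$. Brenner and St\"abler \cite{BS} determined which cohomology classes of vector bundles on a curve are almost zero. Theorem~\ref{main} may also be contrasted with recent negative results. Anghel \cite{An} found graded domains over $\mathbb C$ with no graded maximal Cohen-Macaulay module, and the preprint \cite{Op} gives a complete local domain over $\mathbb C$ with no finitely generated maximal Cohen-Macaulay module at all. Theorem~\ref{main} applies to the local rings in these examples.

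We deduce Theorem~\ref{main} from the following geometric statement, which holds in every characteristic. A {\it finite cover}\/ is a finite surjective morphism of integral schemes.

\begin{theorem}\label{geometric}
Let $Y$ be an integral scheme which is projective over a Noetherian local ring, for example over a field. Let $H$ be an ample line bundle and $A$ a semiample line bundle on $Y$, and let $\eta\in H^i(Y,A)$ with $i\ge1$. For every rational number $\delta>0$ and every finite set $\Sigma\subseteq Y$, there are a finite cover $\pi:Y'\to Y$ and an effective Cartier divisor $D$ on $Y'$ such that:
\begin{enumerate}
\item $D$ is $\QQ$-linearly equivalent to $\delta\pi^*H$;
\item $D$ is disjoint from $\pi^{-1}(\Sigma)$;
\item $\eta$ maps to zero in $H^i(Y',\pi^*A(D))$.
\end{enumerate}
\end{theorem}

For $i=1$, the cover is a multisection of the compactified torsor defined by $\eta$. On curves, this use of torsors appears in \cite{BS}. In higher dimension the problem is to bound the divisor at infinity of the multisection by a small multiple of $H$. We do so by degenerating the torsor to the trivial one, and choosing there a polynomial whose exponents grow rapidly. The reduction of higher cohomology to $H^1$ is modelled on the use of curve fibrations in \cite{Bh2}. The passage to local cohomology combines a factorization argument of Bhatt \cite{Bh1} with the Cohen-Macaulay complexes of Roberts \cite{Ro1}.

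As consequences, we show in \S\ref{plus} that dagger closure captures colons, and that $R^+$ is almost flat over $R$ when $R$ is regular. In \S\ref{cones} we prove the graded version of Theorem~\ref{main}, with homogeneous annihilators of small degree.

\section{Background}\label{background}

We recall the connection with multiplicities, and then collect the facts about almost zero modules and complexes that are needed in the proofs.

\subsection*{Roberts rings}

A $d$-dimensional quotient $T$ of a regular local ring is a Roberts ring if the Riemann-Roch map sends $[T]$ to a cycle of pure dimension $d$. Suppose that $R$ is a complete local domain with $K$ of characteristic zero, and choose a regular subring $S$ over which $R$ is finite. Let $T$ be the integral closure of $S$ in a finite Galois extension of its fraction field containing $K$. Then $T$ is a Roberts ring, and
$$
\chi_\infty(\Fdot)=\frac{\chi(\Fdot\otimes_RT)}{\rank_RT},
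$$
where lengths are taken over $R$; see \cite{Ku1, Ku2} and \cite[Theorem~2.1]{KS}. Thus $R^+$ is a directed union of Roberts rings, each of which computes the Dutta multiplicity. These facts serve only as motivation here.

\subsection*{Almost zero modules}

Fix $R$ and $v$ as in the introduction. The valuation $v$ is nonnegative on $R^+$. The class of almost zero $R^+$-modules is closed under submodules, quotients and direct limits. It is also closed under extensions, because $v(cc')=v(c)+v(c')$. The {\it dagger closure}\/ $I^\dagger$ of an ideal $I\subseteq R$ is the set of $u\in R$ for which there are elements $c\in R^+$ of arbitrarily small valuation with $cu\in IR^+$.

\subsection*{Resolutions of singularities}

An integral excellent Noetherian scheme over $\QQ$ has a resolution of singularities which is the blow-up of a nonzero ideal, by Hironaka and Temkin \cite{Te}. We use the Grauert-Riemenschneider vanishing theorem in the following dual form.

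\begin{theorem}\label{GR}
Let $(T,\q)$ be an excellent normal local domain containing $\QQ$, and let $Y\to\Spec T$ be a projective birational morphism with $Y$ integral and regular. Then
$$
H^i_\q\big(\RG(Y,\OO_Y)\big)=0\qquad\text{for}\quad i<\dim T.
$$
\end{theorem}

In the geometric case this formulation goes back to \cite{HO, Ro1}. The general case is due to Murayama \cite{Mu}.

\subsection*{Factoring through cohomology}

The next lemma is the one used in \cite{Bh1}. We write $\tau^{\le m}$ for the canonical truncation of a complex.

\begin{lemma}\label{factor}
Let $C_0\to C_1\to\cdots\to C_r$ be morphisms in the derived category of a ring, between complexes with no cohomology in negative degrees. Assume that each morphism is zero on $H^q$ for all $q\ge1$, and that $H^q(C_0)=0$ for $q>r$. Then the composite $C_0\to C_r$ factors through the natural morphism $H^0(C_r)\to C_r$.
\end{lemma}

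\begin{proof}
We show by induction on $j$ that $C_0\to C_j$ factors through $\tau^{\le r-j}C_j$. This is clear for $j=0$. If $m=r-j\ge1$, the composite
$$
\tau^{\le m}C_j\to\tau^{\le m}C_{j+1}\to H^m(C_{j+1})[-m]
$$
is determined by its effect on $H^m$, and so is zero. Hence the first arrow lifts to $\tau^{\le m-1}C_{j+1}$.
\end{proof}

\section{Line bundles}

In this section and the next, $(R,\m,k)$ is a Noetherian local ring and $Y$ is an integral projective $R$-scheme. We use the same letter for a line bundle and its pullbacks. A line bundle is {\it semiample}\/ if some positive power is globally generated.

Rational combinations of line bundles and Cartier divisors are written additively. Such a combination is ample, or semiample, if a sufficiently divisible multiple is. The notation $D\sim_\QQ\delta H$ means that $\OO(MD)\cong H^{M\delta}$ for some positive integer $M$ such that $M\delta$ is an integer. Ampleness is preserved by finite pullback, and the sum of an ample and a semiample combination is ample.

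We need to extract roots of sections and of line bundles. Part (3) below is the construction of Bloch and Gieseker \cite{BG}.

\begin{lemma}\label{roots}
Let $G$ be a line bundle on $Y$, and let $M$ be a positive integer.
\begin{enumerate}
\item A section of $G^M$ becomes the $M$th power of a section of $G$ on some finite cover.
\item If $G$ is semiample, it becomes globally generated on some finite cover.
\item If $G$ is semiample, it becomes the $M$th power of a line bundle on some finite cover.
\end{enumerate}
\end{lemma}

\begin{proof}
A scheme which is finite and surjective over $Y$ has an irreducible component that, with its reduced structure, is a finite cover of $Y$. For (1), apply this to the scheme of $M$th roots of the section, inside the total space of $G$. For (2), apply (1) to finitely many sections generating a power of $G$. For (3), we may assume by (2) that $G$ is the pullback of $\OO(1)$ under a morphism $Y\to\PP^r_R$. We then take the fiber product with the endomorphism of $\PP^r_R$ that raises each coordinate to the $M$th power.
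\end{proof}

\begin{lemma}\label{uniform}
If $A$ is a globally generated line bundle on $Y$, there is a globally generated line bundle $B$ such that $H^i(Y,B\otimes A^j)=0$ for all $i\ge1$ and all $j\ge0$.
\end{lemma}

\begin{proof}
Suppose that $A$ is generated by $r+1$ sections. By Serre vanishing, a high power $B$ of an ample bundle has the required property for $0\le j\le r$. For $j>r$, the Koszul complex on these sections is a finite left resolution of $B\otimes A^j$ by direct sums of the bundles $B\otimes A^l$ with $j-r-1\le l\le j-1$. The assertion follows by induction on $j$.
\end{proof}

Finally, we use the openness of ampleness, which requires no flatness hypothesis \cite[Th\'eor\`eme~4.7.1]{EGA}.

\begin{theorem}\label{open}
Let $Z\to S$ be a proper morphism of Noetherian schemes. A line bundle which is ample on the fiber over $s\in S$ is relatively ample over a neighborhood of $s$. In particular, if $S$ is local, a line bundle which is ample on the closed fiber is ample on $Z$.
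\end{theorem}

\section{Projective schemes}

Fix an ample line bundle $H$ on $Y$. Let $U\subseteq Y$ be open, and let $A$ be a line bundle on $Y$. We call a class $\eta\in H^i(U,A)$ {\it negligible}\/ if, for every rational $\delta>0$ and every finite set $\Sigma\subseteq Y$, there are a finite cover $\pi:Y'\to Y$ and an effective Cartier divisor $D\sim_\QQ\delta H$ on $Y'$, disjoint from $\pi^{-1}(\Sigma)$, such that $\eta$ maps to zero in $H^i(\pi^{-1}U,A(D))$. A class is negligible if its pullback to some finite cover is negligible.

We call $U$ {\it basic}\/ if it is the locus $Y_a$ where a section $a$ of a semiample line bundle does not vanish. The scheme $Y$ is itself basic. Finite intersections of basic open sets are basic, and so are their preimages in finite covers.

\bigskip

\noindent{\it Proof of Theorem~\ref{geometric}.} We must show that each class in $H^i(Y,A)$ is negligible, for $i\ge1$ and $A$ semiample. The argument rests on the following lemma about first cohomology.

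\begin{lemma}\label{key}
Let $A$ be a globally generated line bundle on $Y$, and let $\alpha\in H^1(Y,A)$. For every rational $\delta>0$ and every finite set $\Sigma\subseteq Y$, there are a finite cover $\pi:Y'\to Y$ and an effective Cartier divisor $D$ on $Y'$, disjoint from $\pi^{-1}(\Sigma)$, such that $\delta H-D$ is ample and $\alpha$ maps to zero in $H^1(Y',A(D))$.
\end{lemma}

We assume the lemma for the moment and prove the theorem. In the definition of a negligible class, and in the lemma, we may take $\Sigma$ to be a nonempty set of closed points. Indeed, $\pi(D)$ is closed, so it misses a point if it misses a specialization of that point.

\medskip

{\it Classes in $H^1(Y,A)$, with $A$ semiample, are negligible.} By Lemma~\ref{roots} (2) we may assume that $A$ is globally generated. Take $\pi$ and $D$ from Lemma~\ref{key}. For $M$ large and divisible, the line bundle $G=H^{M\delta}(-MD)$ has a section $s$ that vanishes at no point of $\pi^{-1}(\Sigma)$. By Lemma~\ref{roots}, after a further finite cover we have $G=G_1^M$ and $s=s_1^M$ for a section $s_1$ of a line bundle $G_1$. The divisor $D+\operatorname{div}(s_1)$ is $\QQ$-linearly equivalent to $\delta H$, misses the preimage of $\Sigma$, and contains $D$. It therefore has the required properties.

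\medskip

{\it The same holds for $H^1(U,A)$ when $U$ is basic.} Write $U=Y_a$, where $a$ is a section of a semiample bundle $G$. Then
$$
H^1(U,A)=\varinjlim_l H^1(Y,A\otimes G^l),
$$
with transition maps given by $a$. So a class on $U$ has the form $\alpha/a^l$ for some $\alpha\in H^1(Y,A\otimes G^l)$. Since $A\otimes G^l$ is semiample, $\alpha$ is negligible, and hence so is $\alpha/a^l$.

\medskip

{\it Higher cohomology.} Embed $Y$ in $\PP^n_R$. Multiplication of binary linear forms is a finite surjective morphism $(\PP^1_R)^n\to\PP^n_R$. After replacing $Y$ by a finite cover, we may therefore assume that there is a finite morphism
$$
(p_1,\dots,p_n):Y\to(\PP^1_R)^n.
$$
We prove the following assertion by induction on $j$, for $0\le j\le n$, and simultaneously for all finite covers of $Y$:
\begin{quote}
If $U$ is basic and $(p_1,\dots,p_j):U\to(\PP^1_R)^j$ is an affine morphism, then every class in $H^i(U,A)$ is negligible, for all $i\ge1$ and all semiample $A$.
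\end{quote}
The case $j=n$ and $U=Y$ is the theorem. If $j=0$, then $U$ is affine and there is nothing to prove. Suppose that $j\ge1$, and let $\eta\in H^i(U,A)$. The case $i=1$ has been settled, so assume $i\ge2$. Fix $\delta$ and $\Sigma$. In what follows we keep the same notation for the preimages of $\Sigma$ and of open sets in finite covers.

Let $U_0$ and $U_1$ be the preimages in $U$, under $p_j$, of the two standard affine charts of $\PP^1_R$. The open sets $U_0$, $U_1$ and $U_0\cap U_1$ are basic, and are affine over $(\PP^1_R)^{j-1}$. Apply the induction hypothesis to $\eta|_{U_0}$, and then, on the resulting cover, to the pullback of $\eta|_{U_1}$. We obtain a finite cover and effective divisors $D_0,D_1\sim_\QQ(\delta/3)H$, missing $\Sigma$, such that the image of $\eta$ in
$$
H^i(U,A'),\qquad\text{where}\quad A'=A(D_0+D_1),
$$
restricts to zero on both $U_0$ and $U_1$. By the Mayer-Vietoris sequence, this image comes from a class in $H^{i-1}(U_0\cap U_1,A')$. Now $i-1\ge1$, and $A'$ is semiample. By the induction hypothesis, the latter class is killed on a further cover by a divisor $D_2\sim_\QQ(\delta/3)H$ missing $\Sigma$. Then $D_0+D_1+D_2$ kills $\eta$, which completes the induction.

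\bigskip

It remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{key}]
The proof makes two general choices, each of a $k$-point in a nonempty open subset of an affine space over $k$. If $k$ is finite, such a point exists over a finite extension of $k$, which is the residue field of a finite free local $R$-algebra $R_1$. In that case we replace $R$ and $Y$ by $R_1$ and $Y\times_RR_1$, and $\Sigma$ by its preimage. This is harmless, since integrality is needed only at the end, where we select a component dominating the original $Y$. As noted above, we may assume that $\Sigma$ is a nonempty set of closed points. It then lies in the closed fiber $Y_k$.

\medskip\noindent
(1) {\it Choice of exponents and coefficients.} Choose $B$ as in Lemma~\ref{uniform}, and an integer $n\ge\max\{1,\dim Y_k\}$. Set $e_0=0$. For $i=0,\dots,n-1$ in turn, choose a positive integer $m_i$ so large that
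\begin{equation}\label{growth}
\frac{\delta}{2}H-\frac{1}{m_i}(B+e_iA)\quad\text{is ample},
\end{equation}
and set $e_{i+1}=e_i+m_i$. Let $N=e_n$.

The bundles $B\otimes A^{e_i}$ are globally generated, and $n+1>\dim Y_k$. Hence general sections
$$
b_i\in H^0(Y,B\otimes A^{e_i}),\qquad 0\le i\le n,
$$
have no common zero on $Y_k$, and $b_0$ vanishes at no point of $\Sigma$. By properness, the $b_i$ have no common zero on $Y$.

\medskip\noindent
(2) {\it A family of torsors.} Let $Y[t]=Y\times_R\Spec R[t]$. The class $t\alpha\in\Ext^1_{Y[t]}(A^{-1},\OO)$ defines an extension
$$
0\to\OO\to\mathcal E\to A^{-1}\to0.
$$
Let $P=\Proj(\Sym\mathcal E)$, a $\PP^1$-bundle over $Y[t]$. Write $\xi=\OO_P(1)$, and let $w\in H^0(P,\xi)$ be the composite $\OO\to\mathcal E\to\xi$. Since $w$ extends to $\mathcal E$, the pushout of the extension along $w$ splits on $P$. That is,
\begin{equation}\label{kill}
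w\cdot t\alpha=0\quad\text{in}\quad H^1(P,A\otimes\xi).
\end{equation}

Over $t=0$ the extension splits. On the corresponding bundle $P_0\to Y$ we thus have a section $z\in H^0(P_0,\xi\otimes A)$ such that $w$ and $z$ are homogeneous coordinates on the fibers. Define
$$
F_0=\sum_{i=0}^n b_i\,w^{e_i}z^{N-e_i}\ \in\ H^0(P_0,\xi^N\otimes A^N\otimes B).
$$
The direct image of $\xi^N\otimes A^N\otimes B$ on $Y[t]$ is $\Sym^N\mathcal E\otimes A^N\otimes B$. This vector bundle has a filtration with quotients $B\otimes A^j$ for $0\le j\le N$, so its first cohomology vanishes, by the choice of $B$. The long exact sequence for multiplication by $t$ now shows that $F_0$ lifts to a section
$$
F\in H^0(P,\xi^N\otimes A^N\otimes B).
$$
Let $Z\subseteq P$ be the zero scheme of $F$, and let $Z_0\subseteq P_0$ be that of $F_0$. Since the $b_i$ have no common zero, $F_0$ is a nonzero binary form on each fiber, and $Z_0\to Y$ is finite.

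\medskip\noindent
(3) {\it The combination $\delta H-\xi$ is ample on $Z_0$.} For $0\le i\le n-1$ set
$$
q_i=\sum_{l\le i}b_l\,w^{e_l}z^{e_i-e_l},\qquad
r_i=\sum_{l>i}b_l\,w^{e_l-e_{i+1}}z^{N-e_l},
$$
so that $F_0=z^{N-e_i}q_i+w^{e_{i+1}}r_i$. On $Z_0$, the sections
$$
\frac{q_i}{w^{e_{i+1}}}\quad\text{on }\{w\ne0\}
\qquad\text{and}\qquad
-\frac{r_i}{z^{N-e_i}}\quad\text{on }\{z\ne0\}
$$
agree on the overlap. They glue to a section
$$
\sigma_i\in H^0(Z_0,\xi^{-m_i}\otimes A^{e_i}\otimes B).
$$

We claim that $\sigma_0,\dots,\sigma_{n-1}$ have no common zero. At a common zero with $w\ne0$, all of $q_0,\dots,q_{n-1}$ vanish, and so does $q_n:=F_0$. The identities
$$
q_0=b_0,\qquad q_i=z^{m_{i-1}}q_{i-1}+b_iw^{e_i}\quad(1\le i\le n)
$$
then show that all the $b_i$ vanish, which is impossible. At a common zero with $w=0$, we have $z\ne0$, and the vanishing sections $F_0$ and $r_i$ take the values $b_0z^N$ and $b_{i+1}z^{N-e_{i+1}}$. Again all the $b_i$ vanish. This proves the claim.

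Take $M$ large and divisible. By \eqref{growth}, each of the line bundles
$$
\frac{M\delta}{2}H-\frac{M}{m_i}(B+e_iA)
$$
is globally generated. The products of its sections with $\sigma_i^{M/m_i}$ are sections of $M(\frac\delta2H-\xi)$, and they generate that bundle wherever $\sigma_i\ne0$. By the claim, $\frac\delta2H-\xi$ is semiample on $Z_0$. As $H$ is ample on $Z_0$, so is $\delta H-\xi$.

\medskip\noindent
(4) {\it Moving to a nonzero value of $t$.} The morphism $Z\to\Spec R[t]$ is proper. Consider the points of the line $\Spec k[t]$ at which the fiber of $Z$ has the following two properties:
\begin{enumerate}
\item[(a)] $\delta H-\xi$ is ample on it;
\item[(b)] it has no point over $\Sigma$ at which $w=0$.
\end{enumerate}
These points form an open set, by Theorem~\ref{open} and properness. The set contains $t=0$, by step (3) and because $b_0$ does not vanish on $\Sigma$. Choose a unit $\lambda\in R$ whose residue lies in this open set, and let $Z_\lambda\subseteq Z$ be the subscheme defined by $t=\lambda$.

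By Theorem~\ref{open}, $\delta H-\xi$ is ample on $Z_\lambda$. It has degree $-1$ on the fibers of the $\PP^1$-bundle, so $Z_\lambda$ contains none of them. Each fiber of $Z_\lambda\to Y$ is therefore the zero scheme of a nonzero binary form of degree $N\ge1$, and this morphism is finite and surjective. Let $Y'$ be an irreducible component of $Z_\lambda$ that dominates $Y$, with its reduced structure.

By (b), the section $w$ vanishes at no point of $Y'$ over $\Sigma$. So it defines an effective Cartier divisor $D$ on $Y'$ which misses the preimage of $\Sigma$, and $\OO(D)=\xi$. Hence $\delta H-D$ is ample. Finally, \eqref{kill} gives $w\cdot\lambda\alpha=0$ in $H^1(Y',A(D))$, and $\lambda$ is a unit.
\end{proof}

\section{Absolute integral closures}\label{plus}

We now convert small divisors into elements of small valuation. A {\it finite extension}\/ of $R$ will mean a subring of $R^+$ that is module-finite over $R$. The following theorem holds in every characteristic.

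\begin{theorem}\label{almostsplit}
Let $R$ be a Noetherian local domain, and let $v$ be a real valuation of $\overline K$ which is nonnegative on $R$. Let $Y$ be an integral projective $R$-scheme that is dominant and generically finite over $\Spec R$. Embed its function field in $\overline K$ over $K$, and set $T=H^0(Y,\OO_Y)$.

For every $\varepsilon>0$, there are a finite extension $T'\supseteq T$ and an element $c\in T'$ with $v(c)<\varepsilon$ such that multiplication by $c$ factors as
$$
T\longrightarrow\RG(Y,\OO_Y)\longrightarrow T'
$$
in the derived category of $R$, where the first arrow is the natural one.
\end{theorem}

\noindent{\it Proof.} Whenever we pass to a finite cover, we extend the embedding of function fields in $\overline K$. The ring of global functions on the cover is then a finite extension of $R$.

We first treat one class $\eta\in H^q(Y,\OO_Y)$ with $q\ge1$. Let $H$ be ample on $Y$. Since $Y$ is generically finite over an affine scheme, $H^{-1}$ has a nonzero global section $\theta$. By the valuative criterion of properness, $v$ has a center $y\in Y$. Trivialize $H$ near $y$, and let $\gamma\ge0$ be the value of $v$ on $\theta$ in this trivialization. Choose a rational $\delta>0$ with $\delta\gamma<\varepsilon$, and apply Theorem~\ref{geometric} with $\Sigma=\{y\}$.

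We obtain a finite cover $Y'$, a divisor $D$ and an isomorphism $\OO(MD)\cong H^{M\delta}$, such that the canonical section $w$ of $\OO(D)$ kills $\eta$. The section $\theta^{M\delta}$ of $\OO(-MD)$ has an $M$th root $\theta_1\in H^0(Y',\OO(-D))$, after a further finite cover. Set
$$
c=\theta_1w\in H^0(Y',\OO_{Y'}).
$$
Then $c\eta=0$. The center of $v$ on $Y'$ lies over $y$, and so $w$ does not vanish there. The equation $c^M=\theta^{M\delta}w^M$ gives $v(c)=\delta\gamma<\varepsilon$.

The $R$-module $\bigoplus_{q\ge1}H^q(Y,\OO_Y)$ is finitely generated. Treat its generators one after another, each on the cover already constructed, and multiply the resulting elements. We obtain a finite cover $\pi:Y'\to Y$ and a function $c$ on $Y'$, of arbitrarily small valuation, such that
$$
c\,\pi^*:\RG(Y,\OO_Y)\to\RG(Y',\OO_{Y'})
$$
is zero on $H^q$ for every $q\ge1$.

Choose $r\ge1$ with $H^q(Y,\OO_Y)=0$ for $q>r$, and perform this construction $r$ times. This gives a tower $Y_r\to\cdots\to Y_0=Y$ and elements $c_1,\dots,c_r$ with $v(c_j)<\varepsilon/r$. By Lemma~\ref{factor}, the composite of the $r$ morphisms factors through $T'=H^0(Y_r,\OO_{Y_r})$. On $H^0$ it is multiplication by $c=c_1\cdots c_r$. \qed

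\bigskip

\noindent{\it Proof of Theorem~\ref{main}.} We first show that
\begin{equation}\label{primes}
H^i_\p\big((R^+)_\p\big)\ \text{ is almost zero, for all }\p\in\Spec R\text{ and }i<\height\p.
\end{equation}
If $R/\p$ has positive characteristic, this module is zero, by Theorem~\ref{HHB} applied to $R_\p$. Suppose then that $R_\p$ contains $\QQ$.

Since $R$ is excellent, $R^+$ is the directed union of its normal finite extensions. So a given class $\eta$ comes from $H^i_\p(T_\p)$ for some normal finite extension $T$. Choose a nonzero ideal of $T\otimes\QQ$ whose blow-up is regular, and let $Y\to\Spec T$ be the blow-up of its contraction to $T$. Then $H^0(Y,\OO_Y)=T$, and $Y\otimes\QQ$ is regular. Set $C=\RG(Y,\OO_Y)$. Since $R$ is universally catenary, each prime $\q$ of $T$ lying over $\p$ has the same height as $\p$. Theorem~\ref{GR} therefore gives
$$
H^i_\p(C_\p)=\bigoplus_{\q\text{ over }\p}H^i_\q(C_\q)=0\qquad\text{for}\quad i<\height\p.
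$$
By Theorem~\ref{almostsplit}, there are elements $c$ of arbitrarily small valuation for which $c:T\to R^+$ factors through $C$. Each of them kills $\eta$, and this proves \eqref{primes}.

We prove (1) by Noetherian induction on $I$. Let $\eta\in H^i_I(R^+)$ with $i<\height I$, and let $\p$ be a minimal prime of $I$. Then $H^i_I(R^+)_\p=H^i_\p((R^+)_\p)$. By \eqref{primes}, there are $c\in R^+$ with $v(c)<\varepsilon/2$ and $x\in R\setminus\p$ such that $xc\eta=0$. If $x$ is a unit, we are done. Otherwise, the exact sequence
$$
H^i_{I+(x)}(R^+)\to H^i_I(R^+)\to H^i_I(R^+)_x
$$
shows that $c\eta$ comes from $H^i_{I+(x)}(R^+)$. The ideal $I+(x)$ is strictly larger than $I$, so this module is almost zero by induction. Hence $c\eta$ is killed by an element of valuation less than $\varepsilon/2$, and (1) follows.

Next, let $0\to F_j\to\cdots\to F_0\to0$ be a complex of finitely generated free $R$-modules whose homology is supported in $V(I)$, where $\height I\ge j$. Then $\Fdot\otimes R^+$ is isomorphic to $\Fdot\otimes\RG_I(R^+)$ in the derived category of $R^+$. Its $i$th homology therefore has a finite filtration by subquotients of the modules $F_a\otimes H^b_I(R^+)$ with $a-b=i$. If $i\ge1$, then $b<j$, and (1) shows that
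\begin{equation}\label{acyclic}
H_i(\Fdot\otimes_RR^+)\ \text{ is almost zero for }i\ge1.
\end{equation}
Since $R$ is a catenary local domain, the ideal $(x_1,\dots,x_j)$ in (2) has height $j$. So \eqref{acyclic} applies to the Koszul complex on $x_1,\dots,x_j$. The module in (2) is a quotient of $H_1(x_1,\dots,x_j;R^+)$, and is thus almost zero. \qed

\bigskip

\begin{corollary}\label{consequences}
Let $R$ be an excellent local domain of dimension $d$, and let $v$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item If $\Fdot$ is a complex of finitely generated free modules in degrees $0,\dots,d$ with homology of finite length, then $H_i(\Fdot\otimes_RR^+)$ is almost zero for $i\ge1$.
\item If $x_1,\dots,x_j$ is part of a system of parameters, then
$$
(x_1,\dots,x_{j-1}):_Rx_j\ \subseteq\ (x_1,\dots,x_{j-1})^\dagger.
$$
\item If $R$ is regular, then $\Tor_i^R(M,R^+)$ is almost zero for every $R$-module $M$ and every $i\ge1$.
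\end{enumerate}
\end{corollary}

\begin{proof}
Statement (1) is a case of \eqref{acyclic}, and (2) is immediate from Theorem~\ref{main} (2). We prove (3) by descending induction on $i$, the case $i>d$ being trivial. Using direct limits and prime filtrations, we may assume that $M=R/\p$. Choose a regular sequence $x_1,\dots,x_j$ in $\p$ with $j=\height\p$. There is an embedding $R/\p\to R/(x_1,\dots,x_j)$; let $Q$ be its cokernel. In the exact sequence
$$
\Tor_{i+1}^R(Q,R^+)\to\Tor_i^R(R/\p,R^+)\to H_i(x_1,\dots,x_j;R^+),
$$
the first term is almost zero by induction, and the last by \eqref{acyclic}.
\end{proof}

\begin{remark}
In equal characteristic zero, the annihilators cannot be taken to be high roots of one fixed element. Let $R$ be a normal domain containing $\QQ$, let $g\in R$ be nonzero, and let $N$ exceed the order of $g$ at every height one prime. Let $T$ be a finite extension containing $g^{1/N}$. For $x\in T$, the field trace $\Tr(x/g^{1/N})$ has order greater than $-1$ at every height one prime of $R$, and so it lies in $R$. Dividing by the degree of the extension, we obtain an $R$-linear map $T\to R$ sending $g^{1/N}$ to $1$. Consequently $g^{1/N}$ kills no nonzero class from $H^i_\m(R)$.
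\end{remark}

\section{Affine cones}\label{cones}

For graded rings it is natural to ask, as in \cite{RSS}, for homogeneous annihilators of small degree. These exist as well, and a single one works for all the classes at once.

\begin{theorem}\label{graded}
Let $R$ be an $\mathbb N$-graded domain of dimension $d\ge1$, finitely generated over a field $R_0=k$ of characteristic zero, with homogeneous maximal ideal $\m$. For every $\varepsilon>0$, there are a $\QQ$-graded domain $R'$, which is a module-finite graded extension of $R$, and a nonzero homogeneous element $c\in R'$ of degree less than $\varepsilon$, such that $c$ kills the images of the maps
$$
H^i_\m(R)\to H^i_\m(R')\quad\text{for }i<d,
\qquad\text{and}\qquad
H^d_\m(R)_{\ge0}\to H^d_\m(R').
$$
\end{theorem}

\noindent{\it Proof.} Adjoin roots of a homogeneous system of parameters, and reduce modulo a minimal prime. This replaces $R$ by a graded finite extension domain, and allows us to assume that $R$ has a system of parameters of degree one. Let $Y\to\Proj R$ be a projective resolution, and let $L$ be the pullback of $\OO(1)$. The bundle $L$ is big, and it is generated by the $d$ parameters.

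Suppose that $Y'$ is a finite cover of $Y$, and that $G$ is a line bundle on $Y'$ with an isomorphism $G^e\cong L$. Set
$$
C(Y',G)=\bigoplus_{j\ge0}\RG(Y',G^j),
$$
with the $j$th summand in degree $j/e$. This complex computes the cohomology of the structure sheaf of $W'=\Spec_{Y'}\bigoplus_{j\ge0}G^j$. The parameters give a finite morphism $W'\to Y'\times\mathbb A^d_k$, so $W'$ is proper over $\Spec R$. Hence $C(Y',G)$ has finitely generated cohomology over $R$, and its $H^0$ is a $\QQ$-graded domain that is module-finite over $R$.

Let $C=C(Y,L)$. The preimage of $\m$ in $\Spec_Y\bigoplus_{j\ge0}L^j$ is the zero section, with complement $\Spec_Y\bigoplus_{j\in\mathbb Z}L^j$. Thus
$$
H^i_\m(C)=\bigoplus_{j<0}H^{i-1}(Y,L^j).
$$
This module is zero for $i<d$, by the Kawamata-Viehweg vanishing theorem \cite[Theorem~4.3.1]{La}, and it lies in negative degrees for $i=d$. So all the classes in the statement map to zero under $R\to C$. It suffices to find $R'$ and $c$ such that $c:R\to R'$ factors through $C$.

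Consider a pair $(Y',G)$ as above, and a class $\eta\in H^q(Y',G^j)$ with $q\ge1$ and $j\ge0$. Let $H$ be ample on $Y'$. Since $G$ is big, there are $a\ge1$ and a nonzero section $\theta$ of $G^a\otimes H^{-1}$. Since $G^j$ is semiample, we may apply Theorem~\ref{geometric} with $\delta=1/N$, for any positive integer $N$. On a finite cover we obtain a divisor $D$ whose canonical section $w$ kills $\eta$, with $\OO(MND)\cong H^M$ for some $M$. By Lemma~\ref{roots} (3) we may assume that $G=G_1^N$ on this cover. Then
$$
\big(G_1^a(-D)\big)^{MN}\cong(G^a\otimes H^{-1})^M,
$$
so on a further cover $\theta^M$ has an $MN$th root $\theta_1$, a section of $G_1^a(-D)$. The product $\theta_1w$ is a nonzero section of $G_1^a$ which kills $\eta$. Its degree is $a/(eN)$, which is as small as we please.

As in the proof of Theorem~\ref{almostsplit}, we apply this to finitely many homogeneous generators of the higher cohomology, and then repeat the whole step $d$ times. We obtain morphisms
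$$
C=C(Y,L)\to C(Y_1,L_1)\to\cdots\to C(Y_d,L_d),
$$
each of which is a pullback followed by multiplication by a nonzero homogeneous element of degree less than $\varepsilon/d$, and is zero on $H^q$ for $q\ge1$. By Lemma~\ref{factor}, the composite factors through $R'=H^0(C(Y_d,L_d))$. We take $c$ to be the product of the $d$ elements. \qed

\begin{remark}
In characteristic $p$, dagger closure agrees with tight closure for complete local domains and the valuations considered in \cite{HH1}. Corollary~\ref{consequences} (2) shows that in characteristic zero the two operations share the colon-capturing property. We do not know whether they agree on all ideals.
\end{remark}

\end{document}
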